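\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cJ}{\mathcal J}\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}\newcommand{\sa}{\mathsf a}\newcommand{\sG}{\mathsf G}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}

\begin{document}

\title[Extended states on quantum graphs]{Extended states on quantum graphs with random vertex couplings at every disorder}
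\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum graphs over $\ZZ^d$, $d\ge3$, with independent Gaussian coupling constants at the vertices. For arbitrary edge lengths, edge potentials and disorder strength, the spectrum is purely absolutely continuous on an open set of energies of density one at infinity. Under explicit conditions the same holds on intervals adjacent to the Dirichlet eigenvalues, however strong the disorder. Both results follow from a delocalization criterion for lattice operators which remains effective near band edges and for strongly anisotropic hopping.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the extended states of the random Kirchhoff model, the quantum graph over $\ZZ^d$ whose disorder sits in the coupling constants at the vertices. We show that for $d\ge3$ and Gaussian couplings the model has both pure point and absolutely continuous spectrum \emph{at every strength of the disorder}.

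Klopp and Pankrashkin \cite{KP} reduced the model to a family of energy-dependent lattice operators. For compactly supported couplings they proved localization at band edges, and at strong disorder away from the Dirichlet eigenvalues of the edges. They left open what strong disorder does near these eigenvalues. For $d=1$ the Dirichlet eigenvalues are critical energies for transport \cite{DKS}. Localization for random edge potentials was proved in \cite{EHS}, and absolutely continuous spectrum for weakly disordered tree graphs in \cite{ASW}. For the Anderson model on $\ZZ^d$, delocalization was long confined to finite scales \cite{ESY,BDH}. The recent preprint \cite{O} obtains absolutely continuous spectrum for a weak uniform potential, with isotropic hopping, on one interval at a fixed distance from the band edge. This does not cover the operators arising from quantum graphs. Their hopping is anisotropic, and at a Dirichlet eigenvalue it diverges while the energy runs into a band edge.

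Our method follows the plan of \cite{O}, and we owe the following ideas to that work. The potential is revealed gradually, in exchange for a self-consistent damping. One controls the fourth moments of the resolvent, its entrywise square, and the Laplacian given by the Ward identity. Failed local trials are repaired at later scales, and a rank estimate removes the damping at the end. Some of these controls appear already in \cite{BDH}. No result of \cite{O} is used. We work with a Brownian flow under which the resolvent is a martingale, as in \cite{vSW}, and we repair failures one site at a time. This gives a complete proof of moderate length, with constants that survive the degenerations just described.

The central statement is theorem~\ref{th-crit}, which derives delocalization from three inequalities for a non-random resolvent. Theorem~\ref{th-red} transfers its conclusion to quantum graphs. In section~\ref{s-high} we prove that, for any lengths, potentials and disorder, the absolutely continuous spectrum fills a set of density one at high energy. There we also treat the Anderson model, on $\ZZ^3$ up to distance $\lambda^{2-\varepsilon}$ from the band edges. Section~\ref{s-dir} takes up the question of \cite{KP}: next to a Dirichlet eigenvalue, absolutely continuous spectrum can survive arbitrarily strong disorder. For the cubic equilateral graph with couplings of positive mean, the transition takes place at distance of order $1/\lambda$ from the eigenvalue. We treat Gaussian couplings only, and we do not prove that the two spectral types are separated by a single energy.

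\section{The quantum graph and its lattice operators}

\subsection{Reduction to the vertices}

The vertex set is $\ZZ^d$, with standard basis $e_1,\dots,e_d$. The edge from $x$ to $x+e_j$ is a copy of $[0,l_j]$ and carries a real potential $U_j\in L^2[0,l_j]$. The operator $H$ acts on this edge as $f\mapsto-f''+U_jf$. Functions in its domain are continuous, and the sum of their outgoing derivatives at a vertex $x$ equals $\alpha(x)f(x)$. We write $A$ for multiplication by $\alpha$ in $\ell^2(\ZZ^d)$, $H^0$ for the operator with Dirichlet conditions at all vertices, and $\Sigma_D$ for the discrete set $\operatorname{spec}H^0$.

Let $\varphi_j,\vartheta_j$ solve $-y''+U_jy=zy$ with $\varphi_j(0)=\vartheta_j'(0)=0$ and $\varphi_j'(0)=\vartheta_j(0)=1$. Put
\[
b_j(z)=1/\varphi_j(l_j;z),\qquad \chi_j(z)=\vartheta_j(l_j;z)+\varphi_j'(l_j;z),
\]
and let $M(z)$ be the operator in $\ell^2(\ZZ^d)$ with Fourier symbol $\sum_jb_j(z)(2\cos p_j-\chi_j(z))$. Let $\gamma(z)$ map vertex values to the solution of the edge equations taking these values. We use the following facts from \cite{KP,BGP}; they hold for any real $\alpha$. The operator $H$ is self-adjoint. The functions $M,\gamma$ are holomorphic off $\Sigma_D$. The operators $\Im M(z)$, $\Im z>0$, and $M'(E)$, $E\in\RR\setminus\Sigma_D$, are positive and boundedly invertible. Finally,
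\begin{equation}\label{krein}
(H-z)^{-1}=(H^0-z)^{-1}+\gamma(z)\cR(z)\gamma(\bar z)^*,\qquad \cR(z)=(A-M(z))^{-1},
\end{equation}
and $E\notin\Sigma_D$ lies in the spectrum of $H$ exactly when $A-M(E)$ is not boundedly invertible.

\subsection{Random couplings}

From now on $\alpha(x)=\lambda(\bar\alpha+V_x)$, where $\lambda>0$, $\bar\alpha\in\RR$, and the $V_x$ are independent standard Gaussian variables. The spectrum of $H$ is then almost surely $\RR$. We put $\sH(E)=A-M(E)$.

We call a random lattice operator $\sH$ \emph{extended} if, for some $c>0$,
\[
\limsup_{\eta\downarrow0}\PP\big(\Im(\sH-i\eta)^{-1}(0,0)\ge c\big)>0 .
\]
This property is unaffected by multiplying $\sH$ by a non-zero real number. It is also unaffected by conjugation with $(-1)^{x_j}$, which changes the sign of the $j$-th hopping coefficient.

\section{Conditions for the spectral type}

\begin{theorem}\label{th-red}
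Let $I\subset\RR\setminus\Sigma_D$ be open.

\textup{(a)} If $\sH(E)$ is extended for almost every $E\in I$, then almost surely the spectrum of $H$ in $I$ is purely absolutely continuous. The same holds for $-\Delta+\lambda V$ in $\ell^2(\ZZ^d)$, with $\sH(E)=-\Delta+\lambda V-E$.

\textup{(b)} There is $c_d>0$ such that, if $\max_j|b_j|\le c_d\lambda$ on $I$, then almost surely the spectrum of $H$ in $I$ is pure point.
\end{theorem}

\begin{proof}
We adapt arguments of \cite{SW,JL}. The lattice case is the one with $M(z)=z+\Delta$. Let $\mu_x$ be the measure of the Herglotz function $\cR_{xx}$. If $f$ lives on an edge with ends $x,y$, then $\gamma(\bar z)^*f$ is holomorphic near $I$ and supported in $\{x,y\}$. By \eqref{krein} and Stieltjes inversion, the spectral measure of $f$ on $I$ is absolutely continuous with respect to $\mu_x+\mu_y$. So it suffices to find the type of the $\mu_x$.

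We have $\cR_{xx}=(\alpha(x)-\Sigma_x)^{-1}$, where $\Sigma_x$ is a Herglotz function independent of $\alpha(x)$. Since $\int\Im(\alpha-\Sigma_x)^{-1}d\alpha=\pi$, a Lebesgue null set that does not depend on $\alpha(x)$ is almost surely $\mu_x$-null.

Fix $E\in I$. As $\eta\downarrow0$, we have $M(E+i\eta)-M(E)=O(\eta)$ and $\Im M(E+i\eta)\asymp\eta$. The resolvent identity, used in both directions, therefore gives
\begin{equation}\label{compare}
\Im\cR_{xx}(E+i\eta)\asymp\eta\|\cR(E+i\eta)\delta_x\|^2\asymp\eta\|(\sH(E)-i\eta)^{-1}\delta_x\|^2 .
\end{equation}
The last expression equals $\Im(\sH(E)-i\eta)^{-1}(x,x)$.

(a) For neighbours $x,y$ the function $\cR_{xy}$ is not identically zero. Indeed, as $z\to i\infty$ the hopping part of $M(z)$ is small compared with the imaginary part of its diagonal, and the one-step path dominates the Neumann series. As $\cR_{xy}$ is a linear combination of Herglotz functions, its boundary values are non-zero almost everywhere.

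Fix $E$ such that $\sH(E)$ is extended and, almost surely, all entries of $\cR=\cR(E+i0)$ exist and $\cR_{xy}\ne0$ for all neighbours. Almost every $E\in I$ qualifies. By \eqref{compare}, $\PP(\Im\cR_{00}>0)>0$. Adding $s$ to $\alpha(y)$ turns $\cR_{xx}$ into $\cR_{xx}-\cR_{xy}^2/(s^{-1}+\cR_{yy})$. If $\Im\cR_{yy}>0$, this point moves along a non-degenerate circle in the closed upper half-plane, so it is real for at most one $s$. Hence $\PP(\Im\cR_{yy}>0,\ \Im\cR_{xx}=0)=0$. The event $\Im\cR_{00}>0$ is thus almost surely shift invariant, and has probability one.

Consequently $\{E\in I:\Sigma_x(E+i0)\in\RR\}$ is almost surely a null set. It carries the singular part of $\mu_x$ in $I$ and does not depend on $\alpha(x)$. This proves (a).

(b) By the strong disorder theorem of \cite{AM}, the sum $\sum_y\EE|(\sH(E)-i\eta)^{-1}(x,y)|^{1/2}$ is bounded uniformly in $\eta$. So $\|(\sH(E)-i\eta)^{-1}\delta_x\|$, which is monotone in $\eta$, is almost surely bounded. By \eqref{compare}, almost surely $\Im\Sigma_x(E+i\eta)=O(\eta)$ for almost every $E\in I$. The exceptional set does not depend on $\alpha(x)$. Off this set $\Sigma_x$ has a real limit and a finite derivative, so there $\mu_x$ consists of atoms, as in \cite{SW}.
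\end{proof}

\section{A criterion for extended states}

Let $d\ge3$ and $\kappa=10^{-3}5^{-d}$.

\begin{theorem}\label{th-crit}
For every $a\in(0,1/10]$ and $C_1\ge1$ there is $\tau_*>0$ with the following property. Let $0<\tau<\tau_*$. Let $h$ be a real symmetric translation invariant nearest-neighbour operator on $\ZZ^d$ whose hopping coefficients are non-zero and at most $1/\tau$ in modulus. Suppose that $\Im m=1$ and that $g(x)=(h-\tau m)^{-1}(x,0)$ satisfies $g(0)=m$. Put
\[
\hat K(\xi)=\tau\sum_xg(x)^2e^{i\xi\cdot x},\qquad \hat F(\xi)=\tau\sum_x|g(x)|^2e^{i\xi\cdot x}.
\]
Suppose that for some $w_j\in[1,\tau^{-2}]$, with $\cD(\xi)=2\sum_jw_j(1-\cos\xi_j)$,
\begin{gather}
\tau\sum_x|g(x)|^4\le\tau^a/2,\qquad \sup_\xi|\hat K(\xi)|\le\kappa/2,\label{C12}\\
\Big(\frac{1+\kappa/2}{\tau}+\frac{C_1}{\cD(\xi)}\Big)^{-1}\le\tau\big(1-\hat F(\xi)\big)\le C_1\cD(\xi)\quad\text{for all }\xi\neq0.\label{C3}
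\end{gather}
Then $h+\sqrt\tau\,V$ is extended.
\end{theorem}

The proof occupies this section. Constants $C,c$ depend only on $d,a,C_1$, and $\tau_*$ is taken as small as needed.

\subsection{States}

Put $\beta=2000d/a$ and $t_k=\tau^{\beta^k}$ for $k\ge1$. Fix a large integer $n_*$, and let $\eta=t_{n_*}$ and $t_0=\tau+\eta$. We work on the torus $\TT$ whose side is the power of two in $[\eta^{-5},2\eta^{-5})$. A \emph{level} $t$ will decrease from $t_0$ to $\eta$, and $t-\eta$ will be the variance not yet revealed. At level $t$ we write
\[
\delta=t^a,\qquad \e=\delta^{1/100},\qquad\text{so that }t\le\e^{1000}.
\]
Let $R$ and $\rho_j$ be the least powers of two with $R\ge t^{-3}$ and $\rho_j\ge\sqrt{w_j}$. The \emph{tiles} of level $t$ are the dyadic boxes with sides $R\rho_j\le8t^{-4}$. For a tile $Q$, let $Q^+$ be the concentric block of $5^d$ tiles.

A \emph{state} consists of a real function $v$ on $\TT$ and a complex function $Z$ with $\sigma=\Im Z\ge0$. The sites of $\cA=\{\sigma>0\}$ are \emph{active}. The other sites are \emph{closed}, and there $Z=v$. Sites will be closed only at the levels $t_k$, and then at most $t_k^{-2}$ of them in each tile. A path with $n$ vertices meets at most $C(1+nt_k^3)$ tiles of level $t_k$. Hence at level $t$ the closed set is \emph{sparse}: it contains at most $n/10+Ct^{-2}$ vertices of any self-avoiding path with $n$ vertices. Also $|\cA|\ge|\TT|/2$.

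\begin{lemma}\label{lem-decay}
Let $S$ be sparse and let $\sigma\ge t/4$ off $S$. Then $g=(h-Z)^{-1}$ exists, and every column $u=g_{\cdot z}$ satisfies
\[
|u_x|^2\le Ct^{-1}e^{-ct^2|x-z|}\sum_y\sigma_y|u_y|^2,\qquad x\notin S .
\]
\end{lemma}

\begin{proof}
If $(h-Z)u=0$, then taking imaginary parts gives $u=0$ off $S$. If $u_x\ne0$, the equation at $x+e_1$ shows that $u\ne0$ at one of $x+e_1$, $x+2e_1$, $x+e_1\pm e_j$ $(j\ge2)$. Iterating, we get a self-avoiding path of length comparable to the side of $\TT$ with half of its vertices in $S$. This contradicts sparseness.

Give length $0$ to the lattice edges touching $S$ and length $1$ to the others. The resulting distance obeys $d_S(x,y)\ge|x-y|/2-Ct^{-2}$. Let $\omega=\exp(ct^2d_S(z,\cdot))$. Since $\omega_z=1$, we have $\langle(\omega-1)u,(h-Z)u\rangle=0$. The imaginary part of this identity gives
\[
\sum\sigma(\omega-1)|u|^2\le Cc\,t\sum_{x\notin S}\omega_x|u_x|^2\le\tfrac12\sum\sigma\omega|u|^2
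\]
for small $c$. Hence $\sum\sigma\omega|u|^2\le2\sum\sigma|u|^2$.
\end{proof}

The matrix $g$ is symmetric and satisfies the Ward identity $\Im g=g\sigma g^*$. Thus $q_x:=\Im g_{xx}=\sum_y\sigma_y|g_{xy}|^2$, and $\sa=\sigma^{1/2}g\sigma^{1/2}$ has norm at most $1$. From now on matrices and rows $g_x$ are restricted to $\cA$ unless we say otherwise. If $\sigma\asymp t$ and $q\le C$ on $\cA$, then
\begin{equation}\label{rough}
\|g\|\le C/t,\qquad\|g_x\|_2^2\le C/t,\qquad|g_{xy}|\le Ct^{-1/2}e^{-ct^2|x-y|}.
\end{equation}
We set $T_{xy}=|g_{xy}|^2$, $K_{xy}=tg_{xy}^2$, $\Psi_x=t\|g_x\|_4^4$, and for real $f$ on $\cA$
\[
L(f)=\tfrac12\sum_{x,y}\sigma_x\sigma_yT_{xy}(f_x-f_y)^2=\tfrac12\|[\sa,f]\|_{HS}^2 .
\]
The matrix of this form is $L=\sigma q-\sigma T\sigma$.

For $\phi$ on $\TT$ let $\cD(\phi)=\sum_jw_j\|\nabla_j\phi\|^2$. For $\psi$ on $\cA$ let $\cN(\psi,\phi)=t\|\psi\|^2+\cD(\phi)$. Let $W(f)$ be the minimum of $\cN(\psi,\phi)$ over all decompositions $f=\psi+\phi$ on $\cA$. Its dual form on functions $y$ of zero sum is $W^*(y)=\|y\|^2/t+\langle y,\cD^{-1}y\rangle$. Since $d\ge3$ and $w_j\ge1$, the Sobolev inequality gives
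\begin{equation}\label{sob}
\min_{r\in\RR}\|\phi-r\|_6^2\le C\cD(\phi),\qquad\langle y,\cD^{-1}y\rangle\le C\|y\|_{6/5}^2 .
\end{equation}

A state is \emph{regular at level $t$} if, with $\Lambda=C_1(2-\e^{1/4})$,
\begin{gather}
Z_x=v_x+tg_{xx},\qquad|g_{xx}-m|\le\tfrac12-\e^{1/4}\qquad(x\in\cA),\label{I1}\\
\max_x\Psi_x\le\delta,\qquad\|K\|\le\kappa,\label{I2}\\
L(\phi)\le\Lambda\cD(\phi),\qquad L(f)\ge\min_{f=\psi+\phi}\Big(\frac{\sum\sigma q\psi^2}{1+\kappa}+\frac{\cD(\phi)}\Lambda\Big).\label{I3}
\end{gather}
In a regular state $\sigma=tq\asymp t$ and $L\asymp W$.

If $n_*$ is large, there is a regular state at level $t_0$ with $v=0$ and $\cA=\TT$. Indeed, $|\hat K(0)|<1$, so by the implicit function theorem the equation $m'=(h-t_0m')^{-1}(0,0)$ on $\TT$ has a solution with $m'\to m$ as $\eta\to0$. The corresponding kernel converges to $g(\cdot)$ with exponential weights. Hence $(1-\hat F)/\cD$ converges uniformly. The symbol of $L$ tends to $\tau(1-\hat F)$, and \eqref{C12}, \eqref{C3} give \eqref{I1}--\eqref{I3} with room to spare.

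\subsection{Two tools}

A symmetric kernel $e$ defines the form $\cE(f)=\frac12\sum e_{xy}(f_x-f_y)^2$. We call $e$ \emph{negligible} if $|e_{xy}|\le t^{10}(1+|x-y|)^{-d-3}$. Then $\|e\|\le Ct^{10}$ and $|\cE|\le Ct^9W$. We call $e$ \emph{attached} to $Q$ if
\[
|e_{xy}|\le t^{-C}\exp\big(-ct^2(\dist(x,Q)+\dist(y,Q))\big).
\]
The part of such a kernel outside $Q^+\times Q^+$ is negligible, and so is the sum of these parts over all tiles.

\begin{lemma}\label{lem-loc}
\textup{(i)} Let $e^Q$ be attached to $Q$ for each tile $Q$. If $\|e^Q\|\le b$ for all $Q$, then $\|\sum e^Q\|\le5^db+Ct^9$. If $|\cE^Q|\le bW$ for all $Q$, then $|\sum\cE^Q|\le C(b+t^9)W$.

\textup{(ii)} Let $e\ge0$ be negligible for $|x-y|>R$, and let $\mu_x=\sum_ye_{xy}$. Suppose that $\|\mu\|_{\ell^{3/2}(Q)}\le b$ for all tiles and that $\mu\le bt$ on the support of $\psi$. Then $\cE(\psi+\phi)\le C(b+t^9)\cN(\psi,\phi)$.
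\end{lemma}

\begin{proof}
Discard the negligible parts. The norm bound then follows from the overlap of the $Q^+$. Let $\phi_Q$ be $\phi$ minus its mean over the block of $7^d$ tiles around $Q$, multiplied by a Lipschitz cut-off equal to $1$ on $Q^+$ and supported in that block. The sides of a tile are comparable to $R\sqrt{w_j}$, so the Poincar\'e inequality gives $\sum_Q\cD(\phi_Q)\le C\cD(\phi)$. The truncated form $\cE^Q$ takes the same value at $\psi+\phi$ and at $\psi1_{Q^+}+\phi_Q$. Summing over $Q$ proves (i).

In (ii), $\cE(\psi)\le2\sum\mu\psi^2$. By H\"older's inequality and \eqref{sob}, the pairs with $x\in Q$ contribute at most $C\|\mu\|_{\ell^{3/2}(Q^+)}\cD(\phi_Q)$ to $\cE(\phi)$.
\end{proof}

The next lemma is a form of the non-commutative Burkholder inequality. It is proved in the appendix.

\begin{lemma}\label{lem-mart}
Let $\mathsf M(s)=\sum_z\int_0^sX_z\,dB_z$, $s\le s_0$, where the $B_z$ are independent Brownian motions and the $X_z$ are predictable Hermitian matrices. Suppose that $s_0\|\sum X_z^2\|\le r^2$ and $s_0\tr\sum X_z^2\le nr^2$. Then for all integers $j\ge1$ and all $y>0$,
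\[
\PP\big(\sup_s\|\mathsf M(s)\|>yr\big)\le(2j)^jn\,y^{-2j}.
\]
\end{lemma}

By Hermitian dilation and direct sums, the lemma also covers rectangular matrices, vectors, and families of these. We call $r^2$ the \emph{variation}. In all our applications the coefficients decay exponentially away from a bounded number of tiles, so $n\le t^{-C}$ whatever the size of $\TT$. Put $P=7d\beta^2$. Taking $j$ large, we get $\sup\|\mathsf M\|\le r/\e$ outside an event of probability $t^{P+2}$.

A \emph{stage} passes from a regular state at level $t$ to one at level $(1-\theta)t$, where $\theta\in[\e/2,\e]$. It consists of a sweep, possibly a clearing, and a reset. The first two are made of \emph{trials}, one for each tile, taken in a fixed order. A trial modifies the state by means of fresh Brownian motions, and it \emph{succeeds} if certain bounds hold throughout. We always stop it at the first violation.

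\subsection{The sweep}

A subscript $0$ refers to the regular state at the start of the stage. The trial in $Q$ runs the flow
\[
dZ_z=dB_z-g_{zz}\,ds,\qquad dv_z=dB_z,\qquad z\in J=Q\cap\cA,\quad0\le s\le\theta t .
\]
It\^o's formula gives $dg=\sum_{z\in J}g_{\cdot z}g_{z\cdot}\,dB_z$. Write $\Delta$ for changes since the start of the trial. The trial succeeds if $|B_z|\le1$ and, for all $x\in\cA$,
\begin{equation}\label{budget}
\begin{gathered}
|\Delta g_{xx}|\le\e^{48},\qquad\Delta\Psi_x\le40\kappa\e\delta,\qquad\|\Delta K\|\le5\kappa^2\e,\\
\big|\Delta L+sL_0\sigma_0^{-2}1_JL_0\big|\le\e^{3/2}W .
\end{gathered}
\end{equation}

\begin{prop}\label{prop-sweep}
If the earlier trials of the sweep have succeeded, the next one fails with probability at most $t^P$. As long as there is no failure,
\begin{equation}\label{run}
|g_{xx}-(g_0)_{xx}|\le\e^{47},\qquad\Psi_x\le2\delta,\qquad\|K\|\le2\kappa,\qquad|L-L_0|\le\e^{3/4}W .
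\end{equation}
\end{prop}

\begin{proof}
While \eqref{run} holds, $\sigma=\sigma_0(1+O(\e))$ and \eqref{rough} applies. The resolvent identity then shows that the changes of $g$, $K$ and $L$ in a trial are attached to its tile. So is $L_0\sigma_0^{-2}1_JL_0$. Moreover $tL_0\sigma_0^{-2}L_0\le CW$. By lemma~\ref{lem-loc}, the bounds \eqref{budget} imply \eqref{run} with strict inequalities. By continuity, \eqref{run} holds up to the first violation. It remains to estimate the four processes in \eqref{budget} under \eqref{run}. The condition $|B_z|\le1$ fails with exponentially small probability.

For any vector $\zeta$, \eqref{rough} gives $\|tg\zeta\|_2\le C\|\zeta\|_2$ and $\|tg\zeta\|_\infty\le C\sqrt t\|\zeta\|_2$. Hence
\begin{equation}\label{key}
\sum_zT_{xz}|t(g\zeta)_z|^2\le\|g_x\|_4^2\,\|tg\zeta\|_4^2\le C\sqrt\delta\,\|\zeta\|_2^2 .
\end{equation}

\emph{The diagonal.} The martingale $g_{xx}$ has variation at most $\Psi_x\le2\delta$. This gives the first bound.

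\emph{The matrix $K$.} Its drift is $t^{-1}K1_JK$, which contributes at most $4\kappa^2\e$. The coefficient $X_z$ of $dB_z$ is symmetric, and $(X_zf)_x=2g_{xz}\,t(g\zeta^x)_z$ with $\zeta^x_y=g_{xy}f_y$. Since $\sum_x\|\zeta^x\|^2\le C\|f\|^2/t$, \eqref{key} bounds the variation by $C\sqrt\delta$.

\emph{The form $L$.} We have $d\sigma=-q1_J\,ds$, $q$ is a martingale, and $T$ has drift $T1_JT$. So the drift of $L=\sigma q-\sigma T\sigma$ is
\[
-(q-\sigma T)1_J(q-T\sigma)=-L\sigma^{-2}1_JL .
\]
By \eqref{run}, $\|Lf\|^2\le CtW(f)$ and $\|(L-L_0)f\|^2\le tW^*((L-L_0)f)\le t\e^{3/2}W(f)$. Freezing the drift at its value with subscript $0$ therefore costs at most $C\e^{7/4}W$ over the trial.

The coefficient $X_z$ of $dB_z$ is real symmetric, annihilates constants, and is given by
\[
(X_zf)_x=2\sigma_x\Re\big(g_{xz}(g\zeta^x)_z\big),\qquad\zeta^x_y=\sigma_y\bar g_{xy}(f_x-f_y).
\]
Here $\sum_x\|\zeta^x\|^2\le CL(f)$, so \eqref{key} gives $\sum_z\|X_zf\|_2^2\le C\sqrt\delta L(f)$. By H\"older's inequality,
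\[
\sum_z\|X_zf\|_{6/5}^2\le C\max_z\|g_z\|_3^2\sum_x\|tg\zeta^x\|_2^2\le Ct^{-2/3}L(f),
\]
because $\|g_z\|_3^3\le\|g_z\|_2\|g_z\|_4^2\le C/t$. With \eqref{sob} we obtain $t\sum_zW^*(X_zf)\le C\sqrt\delta\,W(f)$. Thus, on functions modulo constants, the martingale part of $W^{-1/2}LW^{-1/2}$ has variation at most $C\sqrt\delta$. The trace in lemma~\ref{lem-mart} is polynomial in $1/t$, as $X_z$ is attached to $Q$ and $W^*(\delta_x-\delta_y)\le C/t$.

\emph{The drift of $\Psi_x$.} Put $\mu_y=tT_{xy}$. Then $\|\mu\|_1\le C$ and $\|\mu\|_2^2\le2t\delta$. The drift is at most $6t^{-1}\langle\mu,T\mu\rangle$. With $f=\mu/\sigma$ and $D=\sum\sigma qf^2\le2.2\,\delta$ we have $\langle\mu,T\mu\rangle=D-L(f)$. Let $y$ be $q\mu$ minus its mean over $\cA$. Then $\|y\|_{6/5}^2\le C\|\mu\|_1^{4/3}\|\mu\|_2^{2/3}\le Ct^{1/3}$. Subtracting the mean changes $\langle y,f\rangle$ and $\sum y^2/(\sigma q)$ by $O(1/(t|\cA|))=O(t)$. The dual form of \eqref{I3}, together with \eqref{run} and \eqref{sob}, gives
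\[
L(f)\ge2\langle y,f\rangle-(1+2\kappa)\sum\frac{y^2}{\sigma q}-C\|y\|_{6/5}^2\ge(1-2\kappa)D-Ct^{1/3}.
\]
So $\langle\mu,T\mu\rangle\le5\kappa\delta$, and the drift contributes at most $30\kappa\e\delta$.

\emph{The fluctuation of $\Psi_x$.} The coefficient of $dB_z$ is $4t\Re(g_{xz}(g\zeta)_z)$, where $\zeta_y=T_{xy}\bar g_{xy}$. The variation is thus at most $Ct^3N^{1/2}\|g\zeta\|_4^2$, where $N=\delta/t$. Split $\zeta=\zeta'+\zeta''$ according to whether $|g_{xy}|>\delta^{1/3}$ or not. Then
\[
\|g\zeta'\|_4\le C\|\zeta'\|_1N^{1/4}\le C\delta^{-1/3}N^{5/4},\qquad
\|g\zeta''\|_4^2\le\|g\zeta''\|_\infty\|g\zeta''\|_2\le CN\cdot\frac{\delta^{1/3}N^{1/2}}t .
\]
The variation is at most $C\delta^{7/3}$, and $\delta^{7/6}/\e$ is much smaller than $\e\delta$.

Lemma~\ref{lem-mart} now gives all the bounds in \eqref{budget}.
\end{proof}

After a successful sweep we replace $t$ by $(1-\theta)t$, also in the definitions of $K$ and $\Psi$. We keep $\e$, $\delta$ and the tiles until the end of the stage. By \eqref{budget}, lemma~\ref{lem-loc} and the choice of $\kappa$,
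\begin{equation}\label{after1}
|Z_x-v_x-tg_{xx}|\le Ct\e^{47},\qquad\Psi_x\le(1-\e/4)t^a,\qquad\|K\|\le(1-\e/4)\kappa .
\end{equation}
Moreover $L=L_0-L_0\pi L_0+O(\e^{3/2})W$, where $\pi$ is the diagonal matrix $\theta(\sigma_0q_0)^{-1}$. For $\psi_1=\pi L_0f$ we have
\[
L_0(f)-\langle L_0f,\pi L_0f\rangle=L_0(f-\psi_1)+\langle\psi_1,\pi^{-1}\psi_1\rangle-L_0(\psi_1),
\]
and $L_0(\psi_1)\le C\e^2L_0(f)$. Applying \eqref{I3} to $f-\psi_1$, we obtain
\begin{equation}\label{after2}
\begin{aligned}
L(\phi)&\le(1+C\e^{3/2})\Lambda\cD(\phi),\\
L(f)&\ge(1-C\e^{3/2})\min_{f=\psi+\phi}\Big(\frac{\sum\sigma_0q_0\psi^2}{1+\kappa+\theta}+\frac{\cD(\phi)}\Lambda\Big).
\end{aligned}
\end{equation}

\subsection{The clearing}

Clearings take place only when the new level $t$ is one of $t_2,\dots,t_{n_*-1}$. In particular $\eta\le t^2$. Each tile $Q$ comes with a list of at most $\e^{-1/4}$ sites, lying in $Q$ or in adjacent tiles, and with an arbitrary real value for each of them. The trial closes these sites and gives them these values. Since the values are arbitrary, they may create resonances. We first close the active sites on which such a resonance could concentrate.

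A \emph{round} closes a set $J\subset\cA$ with $t|J|\le\e^{-48}$ along the path
\[
Z_z(s)=Z_z(0)+B_z(s)-\frac{s}{t-\eta}\big(Z_z(0)-v_z\big),\qquad z\in J,\quad0\le s\le t-\eta .
\]
At the end we put $v_z=Z_z$. During the round, matrices are restricted to the set $\cA$ that was active at its start, and $\Delta$ denotes changes since then. We require
\begin{equation}\label{round1}
|B_z|\le1,\qquad|\Delta g_{xy}|\le\e^{48},\qquad\sqrt t\,\|\Delta g_x\|_2\le\e^{11},\qquad t\|\Delta g\|_{HS}\le\e^{-26}.
\end{equation}

A listed site $z_0$ is treated as follows.

1. If $z_0$ is active, perform a round with $J=\{z_0\}$.

2. Let $u$ be the column $g_{\cdot z_0}$ on $\cA$, multiplied by a constant so that $t\|u\|_2^2=1$. Put $\rho=\|u\|_\infty^2\le1/t$, or $\rho=0$ if the column vanishes on $\cA$. If $\rho>\e^{47}$, perform a round with $J=\{x:|u_x|^2>\e^{48}\}$ and repeat this step. During such a round we keep the normalizing constant fixed and require in addition
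\begin{equation}\label{round2}
\|\Delta u\|_\infty\le\e^{23}\rho^{1/4},\qquad\sqrt t\,\|\Delta u\|_{\ell^2(J)}\le\e^{11},\qquad\sqrt t\,\|u-Y\|_2\le\e^9,
\end{equation}
where $Y(s)=u(0)+\sum_{z\in J}g_{\cdot z}(0)u_z(0)B_z(s)$.

3. Once $\rho\le\e^{47}$, set $Z_{z_0}=v_{z_0}$ equal to the prescribed value.

The trial succeeds if all the bounds hold and no listed site needs more than $\e^{-1/4}$ rounds.

\begin{prop}\label{prop-clear}
If the earlier trials have succeeded, the next clearing trial fails with probability at most $t^P$. It involves only sites of $Q^+$. A successful clearing closes at most $C\e^{-49}/t\le t^{-2}$ sites in each tile. If $\cA'$ is the new active set and primes denote the new state, then on $\cA'$
\begin{equation}\label{total}
|g'_{xy}-g_{xy}|\le\e^{46},\qquad\sqrt t\,\|g'_x-g_x\|_2\le\e^{10}.
\end{equation}
For $\psi$ supported in $\cA'$ one has $|L'(\psi+\phi)-L(\psi+\phi)|\le C\e^{10}\cN(\psi,\phi)$.
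\end{prop}

\begin{proof}
\emph{Consequences of the bounds.} By lemma~\ref{lem-decay}, each set $J$ lies within distance $R$ of $z_0$. This gives the statements on the location and number of closed sites, by induction along the clearing. In particular the closed set together with $J$ stays sparse. By the same lemma and the resolvent identity, the change of $g$ in a round decays exponentially, at rate $ct^2$, away from $J$.

Step 3 changes $g$ by $\varkappa uu^{\mathsf T}$ for some $\varkappa\in\CC$. Since $\|\sa\|\le1$ both before and after, $|\varkappa|\le C$. So step 3 changes entries by at most $C\e^{47}$ and obeys the last two bounds in \eqref{round1}. By lemma~\ref{lem-decay} its effect decays exponentially away from $z_0$.

Any site is within distance $Ct^{-3}$ of at most $C\e^{-1/2}$ operations, and the remaining operations have an exponentially small total effect on its row. Hence \eqref{total} holds at every moment up to the first violation. It follows that $\Psi_x^{1/4}$ increases by at most $(\e^{92}\e^{20})^{1/4}=\e^3\delta^{1/4}$. So up to the first violation
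\[
\Psi_x\le2\delta,\qquad q_x\asymp1,\qquad\|g_x\|_2^2\le C/t .
\]

\emph{One round.} It\^o's formula gives $dg=\sum_{z\in J}g_{\cdot z}g_{z\cdot}(dB_z+\ell_z\,ds)$, with $\ell_z=g_{zz}-(Z_z(0)-v_z)/(t-\eta)$. By \eqref{after1}, \eqref{total}, $\eta\le t^2$ and $|g_{zz}|\le t^{-1/4}$, we have $|\ell_z|\le\e^{40}$. H\"older's inequality and $t|J|\le\e^{-48}$ give
\begin{equation}\label{Jsmall}
t\sum_{z\in J}T_{xz}\le C\e^{26},\qquad t\sum_{z\in J}|g_{xz}|\le C\e^{-11}.
\end{equation}
The vector $u$ obeys $du=\sum_{z\in J}g_{\cdot z}u_z(dB_z+\ell_z\,ds)$. While \eqref{round2} holds, $\|u\|_\infty^2\le4\rho$ and $t\|u\|^2_{\ell^2(J)}\le4$. Hence $t\|u\|_{\ell^1(J)}\le2\e^{-24}$ and
\[
t\sum_{z\in J}T_{xz}|u_z|^2\le t\|g_x\|_4^2\|u\|_{\ell^4(J)}^2\le C\sqrt{\delta\rho}.
\]
These inequalities give the following bounds, up to constant factors:
\[
\begin{array}{c|cccccc}
&\Delta g_{xy}&\sqrt t\,\Delta g_x&t\,\Delta g&\Delta u_x&\sqrt t\,\Delta u|_J&\sqrt t\,(u-Y)\\\hline
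\text{variation}&\e^{100}&\e^{26}&\e^{-48}&\e^{50}\sqrt\rho&\e^{26}&\e^{22}\\
\text{total drift}&\e^{66}&\e^{29}&\e^{-8}&\e^{53}&\e^{16}&\e^{16}
\end{array}
\]
Vectors are measured in $\ell^2$ and $\Delta g$ in the Hilbert--Schmidt norm. For the last column, the coefficient of $dB_z$ in $u-Y$ is $\Delta g_{\cdot z}\,u_z(0)+g_{\cdot z}\,\Delta u_z$, and we use \eqref{round1}, \eqref{round2}. By lemma~\ref{lem-mart}, a round violates its bounds with probability at most $Ct^{P+2}$.

\emph{The number of rounds.} At the end of a round, $Y$ is a Gaussian vector. By the Ward identity and \eqref{Jsmall}, $t\|g_z\|^2_{\ell^2(\cA\setminus J)}\ge c$ for $z\in J$. Hence $\EE\,t\|Y\|^2_{\ell^2(\cA\setminus J)}\ge c$. Any Gaussian vector satisfies $\EE\|Y\|^4\le3(\EE\|Y\|^2)^2$. So by the Paley--Zygmund inequality, with conditional probability at least $1/13$ the round respects its bounds and ends with $t\|u\|^2_{\ell^2(\cA\setminus J)}\ge c$. In that case the new value of $\rho$ is at most $C(\e^{48}+\e^{46}\sqrt\rho)$. We always have $\rho\le1/t=\e^{-100/a}$, so a bounded number of consecutive such rounds brings $\rho$ below $\e^{47}$. The probability that more than $\e^{-1/4}$ rounds are needed, with no violation, is therefore at most $\exp(-c\e^{-1/4})$. This proves the probability estimate.

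\emph{The form $L$.} Extend $\sa'$ by zero and let $e_{xy}=|\sa'_{xy}-\sa_{xy}|^2$. Its row sums obey $\mu\le Ct$ everywhere. On $\cA'$ we have $\mu\le Ct\e^{20}$. This follows from \eqref{total}, and from the fact that the newly closed sites carry a mass $t\sum_zT_{xz}\le C(\e^{-49}\delta)^{1/2}$. The Hilbert--Schmidt bounds and the count of closed sites give $\|\mu\|_{\ell^1(Q)}\le\e^{-54}$. Hence $\|\mu\|_{\ell^{3/2}(Q)}\le Ct^{1/3}\e^{-36}\le\e^{20}$. Now $|\sqrt{L'}-\sqrt L|\le\sqrt\cE$, and lemma~\ref{lem-loc}(ii) applies.
\end{proof}

It follows that \eqref{after2} persists on $\cA'$, with a larger $C$. For the lower bound, take the decomposition $f=\psi+\phi$ on $\cA'$ that minimizes $\cN$, and extend $f$ by $\phi$ to $\cA$. By the Schur test and \eqref{total}, $\|K\|$ increases by at most $C\e^{10}$.

\subsection{The reset}

\begin{prop}\label{prop-reset}
After a successful sweep, and a successful clearing if there is one, $Z$ can be changed on the active set, without changing $v$, so that the state is regular at the new level.
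\end{prop}

\begin{proof}
We have $Z=v+t(\diag g+r)$ with $\|r\|_\infty\le\e^{45}$. We look for $Z'=Z+t\zeta$ with $Z'=v+t\diag g'$. Since $g'=(1-tg\zeta)^{-1}g$, the equation reads
\[
(1-K)\zeta=-r+\diag(t^2g\zeta g'\zeta g).
\]
By \eqref{rough}, for small $\|\zeta\|_\infty$ the last term is $O(\|\zeta\|_\infty^2)$ in $\ell^\infty$, with Lipschitz constant $O(\|\zeta\|_\infty)$.

Let $n=\lceil\log^2t\rceil$. The Ward identity gives $\sum_y|K_{xy}|q_y\le(1+\e^{40})q_x$, so $\|K^j\|_{\infty\to\infty}\le C$ for $j\le n$. Up to a negligible kernel $K$ has range $R$, and $\|K\|\le1/2$. Therefore $\|K^n\|_{\infty\to\infty}\le C(nR)^{d/2}2^{-n}+Cnt^9\le1/2$. Thus $\|(1-K)^{-1}\|_{\infty\to\infty}\le Cn$, and the contraction principle gives a solution with $\|\zeta\|_\infty\le\e^{44}$.

This changes $g_{xy}$ and $\sqrt t\,g_x$ by $O(\e^{44})$. So $\Psi_x^{1/4}$ and $K$ change by $O(\e^{44})$. The identity $[g',f]=(1-tg\zeta)^{-1}[g,f](1-t\zeta g)^{-1}$ shows that $L$ changes by a factor $1+O(\e^{44})$.

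It remains to collect the errors. The slack in \eqref{after1} gives \eqref{I2}. During the stage $g_{xx}$ has moved by $O(\e^{44})$, while $\e^{1/4}$ decreases by at least $c\e^{5/4}$ on passing to the new level. This gives \eqref{I1}, and it absorbs the factors $1\pm C\e^{3/2}$ of \eqref{after2} into $\Lambda$. Finally $\sigma q=(1-\theta)\sigma_0q_0(1+O(\e^{44}))$ and $(1+\kappa+\theta)(1-\theta)\le1+\kappa-\kappa\theta$. This gives \eqref{I3}.
\end{proof}

\subsection{Inserting the true potential}

Let $V^*_x=B^*_x(\tau)$, with independent Brownian motions $B^*_x$. We call them the true motions. We also have an independent supply of auxiliary ones.

\begin{prop}\label{prop-true}
With probability tending to $1$ as $n_*\to\infty$, there is a state, regular at level $\eta$, with $v=V^*$ and $|\cA|\ge|\TT|/2$.
\end{prop}

\begin{proof}
Choose the values of $\theta$ so that the levels pass through all of $t_1,\dots,t_{n_*}$. The stages between $t_k$ and $t_{k+1}$ form \emph{epoch} $k$. A \emph{slot} is a tile in one of the sweeps or clearings. A slot with tile $Q$ may produce a \emph{mark}, namely the set $Q^+$. The mark stays \emph{live} until it is processed or absorbed, as described below.

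The first attempt at a trial uses the next increments of the true motions at sites lying in no live mark, and auxiliary motions elsewhere. If it fails, we undo it, produce the mark $Q^+$, and repeat the trial with auxiliary motions until it succeeds. Thus every stage ends in a regular state.

The marks of epoch $k$ are dealt with in the last stage of epoch $k+1$, provided $k+2<n_*$. Let $Q$ be a tile of that stage and $k_*=\lceil7\beta\rceil$. Consider the marks produced by slots of epoch $k$ whose tiles lie in $Q$. If there are fewer than $k_*$, we process them: their sites form the list of the clearing trial in $Q$, with prescribed values $V^*_x$. This is allowed, because the list has at most $Ck_*t_{k+1}^{-4d}\le\e^{-1/4}$ sites. Otherwise the list is empty, and the slot produces the mark $Q^+$, which absorbs these marks.

By induction, a site in no live mark is of one of two kinds. Either it is closed and $v_x=V^*_x$. Or it is active, $v_x$ is the value of $B^*_x$ at the time reached so far, and the later increments of $B_x^*$ have not been looked at. So the increments used in a first attempt are independent of the past, and the attempt fails with conditional probability at most $t^P$. The slots form a deterministic finite sequence. Hence the failures are dominated by independent Bernoulli variables, one for each slot.

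In this independent model, say that a slot produces a mark if its own variable equals $1$, or if it is a clearing slot receiving at least $k_*$ marks. These marks include the actual ones. Different slots of one epoch depend on disjoint sets of variables.

We claim that a slot of epoch $k$ produces a mark with probability at most $p_k=t_{k+2}^{6d}$. Its own variable contributes at most $p_k/2$, by the choice of $P$. A clearing slot of epoch $k+1$ receives marks from at most $t_{k+2}^{-4d-1}$ slots. It receives $k_*$ or more with probability at most
\[
\big(t_{k+2}^{-4d-1}p_k\big)^{k_*}\le t_{k+3}^{7d}\le p_{k+1}/2 .
\]
The claim follows by induction.

At level $\eta$, only marks of the epochs $n_*-2$ and $n_*-1$ can be live. These epochs have at most $C\eta^{-5d-1}$ slots, and $p_{n_*-2}=\eta^{6d}$. So with probability $1-O(\eta^{d-1})$ no mark is live, and then $v=V^*$.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{th-crit}]
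Here constants may also depend on $\tau$ and $m$, and matrices act on all of $\TT$. Let $\sH=h-V^*$ on $\TT$. In the state of proposition~\ref{prop-true}, $g=(\sH-\eta r)^{-1}$, where $r$ is diagonal, bounded by $|m|+1$ and supported in $\cA$.

Put $Y=g\sigma^{1/2}$. For $x\in\cA$ its row $Y_x$ has $\|Y_x\|^2=q_x\ge1/2$. Also $\|1_\cA Y\|^2\le2/\eta$. Since $\sH Y=\sigma^{1/2}+\eta rY$, we get $\|\sH Y\|^2\le C\eta$.

For $\varepsilon\in(0,1)$ let $\Pi$ be the spectral projection of $\sH$ on $[-\varepsilon\eta,\varepsilon\eta]$. Let $\Pi'$ be the orthogonal projection on the range of $Y^*\Pi$. Then $Y(1-\Pi')=(1-\Pi)\sH^{-1}\cdot\sH Y(1-\Pi')$. Hence for $x\in\cA$
\[
\tfrac12\le C\varepsilon^{-2}\,\Im(\sH-i\eta)^{-1}(x,x)+\|(Y\Pi')_x\|^2,\qquad\sum_{x\in\cA}\|(Y\Pi')_x\|^2\le\frac{2\rank\Pi}\eta .
\]
The Wegner estimate gives $\EE\rank\Pi\le C\varepsilon\eta|\TT|$. Fix $\varepsilon$ small. For large $n_*$, the expected number of sites with $\Im(\sH-i\eta)^{-1}(x,x)\ge c\varepsilon^2$ is then at least $|\TT|/4$. By translation invariance this inequality holds at $x=0$ with probability at least $1/4$. The side of $\TT$ is at least $\eta^{-5}$, so by the Combes--Thomas estimate we may replace $\TT$ by $\ZZ^d$ with an error tending to zero. Since $-V^*$ has the law of $\sqrt\tau\,V$, the theorem follows.
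\end{proof}

\section{Extended states at high energy}\label{s-high}

The next proposition lists lattice operators to which theorem~\ref{th-crit} applies. In $n$ of the directions the hopping may be arbitrarily strong. The proof is in the appendix.

\begin{prop}\label{prop-lat}
Fix $d\ge3$, $0\le n\le d$, $C_2\ge1$ and $b>0$. Let $\sH=e(p)-1+\nu V$, where $e(p)$ is the operator with symbol $2\sum_jk_j^{-2}(1-\cos p_j)$. Assume the following.
\begin{itemize}
\item For some $k\in(0,1]$, the numbers $k_j/k$ $(j\le n)$ and $k_j$ $(j>n)$ lie in $[1/C_2,C_2]$.
\item One has $1<\max e$. The number $1$ is at distance at least $1/C_2$ from all critical values of $e$ and from the band centre $2\sum k_j^{-2}$.
\item Either $\nu\le C_2$ or $n=d$.
\end{itemize}
Put $u=\nu^2k^{\min(n,8-2n)}$. If $u\le(\nu^2k^{2n})^b$ and $u$ is smaller than a constant depending only on $d,C_2,b$, then $\sH$ is extended.
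\end{prop}

\begin{theorem}\label{th-high}
Let $d\ge3$, and let $l_j$, $U_j$, $\bar\alpha$ and $\lambda>0$ be arbitrary. There are $E_0\in\RR$ and an open set $\mathcal O\subset\RR$ with
\[
\lim_{E\to+\infty}\frac{|\mathcal O\cap[0,E]|}E=1
\]
such that, almost surely, the spectrum of $H$ is dense pure point in $(-\infty,E_0)$, and fills $\mathcal O$ and is purely absolutely continuous there.
\end{theorem}

\begin{proof}
As $E\to-\infty$ we have $b_j(E)\to0$, so theorem~\ref{th-red}(b) gives the first claim.

Up to the signs of the hopping coefficients, $\sH(E)$ equals
\[
2\sum_j|b_j|(1-\cos p_j)-\mathsf E+\lambda V,\qquad\mathsf E=2\sum_j|b_j|-\sum_jb_j\chi_j-\lambda\bar\alpha .
\]
The differences between $\mathsf E$ and the critical values of the symbol are $-\sum b_j(\chi_j\pm2)-\lambda\bar\alpha$, with all choices of signs. Its difference with the band centre is $-\sum b_j\chi_j-\lambda\bar\alpha$. Put $E=\varkappa^2$ and $\theta_j=\varkappa l_j$. It is classical that $\varphi_j(l_j)=\varkappa^{-1}\sin\theta_j+O(\varkappa^{-2})$ and $\chi_j=2\cos\theta_j+O(\varkappa^{-1})$. So where all $|\sin\theta_j|>\varepsilon$, these differences divided by $-2\varkappa$ are, up to $O_\varepsilon(1/\varkappa)$,
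\[
\sum_j\frac{\cos\theta_j\pm1}{\sin\theta_j}\qquad\text{and}\qquad\sum_j\cot\theta_j .
\]

Let $\mathcal O_\varepsilon$ be the set of $\varkappa$ for which all $|\sin\theta_j|$ and the moduli of these $2^d+1$ functions exceed $\varepsilon$. Between consecutive zeros of $\prod\sin\theta_j$, each of the functions has derivative at most $-\frac12\sum l_j$. So the complement of $\mathcal O_\varepsilon$ has upper density $O(\varepsilon)$.

For large $\varkappa\in\mathcal O_\varepsilon$ the number $\mathsf E$ lies inside the band, since $|\cos\theta_j|<1$. Also $\mathsf E\asymp|b_j|\asymp\varkappa$. Proposition~\ref{prop-lat} applies to $\sH(E)/\mathsf E$, with $n=0$, $b=1$ and $\nu=O(\lambda/\varkappa)$. So $\sH(E)$ is extended for all $\varkappa\in\mathcal O_\varepsilon$ beyond some $\varkappa_\varepsilon$. Take the union of the corresponding sets of energies over $\varepsilon$, and apply theorem~\ref{th-red}(a).
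\end{proof}

The same proposition applies to the Anderson model. Here $-\Delta$ has spectrum $[0,4d]$.

\begin{theorem}\label{th-and}
Let $d\ge3$ and $0<\varepsilon<2/(d-2)$. For all sufficiently small $\lambda>0$, the operator $-\Delta+\lambda V$ in $\ell^2(\ZZ^d)$ almost surely has purely absolutely continuous spectrum on the set of $E$ with
\[
\min(E,4d-E)>\lambda^{\frac2{d-2}-\varepsilon},\qquad\dist\big(E,\{4,8,\dots,4d-4\}\cup\{2d\}\big)>\varepsilon .
\]
\end{theorem}

\begin{proof}
By symmetry let $E<2d$, and divide the operator by $E$. For $E\ge1$ use proposition~\ref{prop-lat} with $n=0$. For $E<1$ use it with $n=d$, $k_j=k=\sqrt E$ and $\nu=\lambda/E$. Then $u=\lambda^2E^{2-d}\le\lambda^{\varepsilon}$ and $\nu^2k^{2d}\ge\lambda^4$. Conclude by theorem~\ref{th-red}(a).
\end{proof}

For $d=3$ this reaches distance $\lambda^{2-\varepsilon}$ from the band edges. For comparison, with bounded potentials, localization is known from a distance of order $\lambda^2$ outside the band \cite{El}.

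\section{Extended states at the Dirichlet eigenvalues}\label{s-dir}

Let $E_*\in\Sigma_D$, and let $\cJ=\{j:\varphi_j(l_j;E_*)=0\}$ be the set of resonant directions. We call $E_*$ \emph{critical} if $\chi_j(E_*)=2\varsigma_j$ with $\varsigma_j=\pm1$ for all $j\in\cJ$. This is automatic if each $U_j$ is symmetric about the midpoint of its edge, in particular if $U_j=0$. For critical $E_*$ the function
\[
c(E)=\sum_{j\in\cJ}b_j(2\varsigma_j-\chi_j)-\sum_{j\notin\cJ}b_j\chi_j-\lambda\bar\alpha
\]
has a finite limit $c_*$ at $E_*$. Put $B_*=2\sum_{j\notin\cJ}|b_j(E_*)|$.

\begin{theorem}\label{th-dir}
Let $d\ge3$ and $\lambda>0$. Let $E_*$ be critical, with $|\cJ|\le3$. Assume that $c_*\ne2\sum_{j\notin\cJ}\pm b_j(E_*)$ for every choice of signs. Then there is $r>0$ such that, almost surely, the spectrum of $H$ is purely absolutely continuous in $(E_*,E_*+r)$ if $c_*>-B_*$, and in $(E_*-r,E_*)$ if $c_*<B_*$. At least one of the two cases occurs.
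\end{theorem}

The condition $|\cJ|\le3$ always holds for $d=3$. If $\bar\alpha\ne0$, the condition on $c_*$ excludes at most $2^d$ values of $\lambda$.

\begin{proof}
Let $j\in\cJ$. At $E_*$ the Wronskian identity gives $\vartheta_j(l_j)\varphi_j'(l_j)=1$, so $\varphi_j'(l_j)=\varsigma_j$. Also $\varphi_j'(l_j)\,\partial_E\varphi_j(l_j)=N_j$, where $N_j=\int_0^{l_j}\varphi_j^2>0$. Hence
\[
\varsigma_jb_j(E)=\frac{1+O(E-E_*)}{N_j(E-E_*)} .
\]
Up to the signs of the hopping coefficients, $\sH(E)$ equals
\[
2\sum_{j\in\cJ}\varsigma_jb_j(1-\cos p_j)-2\sum_{j\notin\cJ}b_j\cos p_j-c(E)+\lambda V .
\]
Let $\pm$ be the sign of $E-E_*$. In the same sense $\pm\sH(E)$ equals $2\sum_j|b_j|(1-\cos p_j)-\mathsf E\pm\lambda V$, where $\mathsf E\to B_*\pm c_*$ as $E\to E_*$.

Suppose that this limit is positive, and divide by $\mathsf E$. We are then in the setting of proposition~\ref{prop-lat}, with $n=|\cJ|$, $k=|E-E_*|^{1/2}$ and $\nu\asymp1$. The assumption on $c_*$ keeps the bounded critical values away from $1$. The other critical values and the band centre tend to infinity. Since $1\le n\le3$, we have $u\le Ck$ and $\nu^2k^{2n}\ge ck^6$, so we may take $b=1/7$. Thus $\sH(E)$ is extended for $E$ close to $E_*$, and theorem~\ref{th-red}(a) applies.

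Both $B_*+c_*\le0$ and $B_*-c_*\le0$ would force $B_*=c_*=0$, which is excluded.
\end{proof}

For the cubic equilateral graph we can locate the transition.

\begin{corol}
Let $d=3$, $l_j=l$, $U_j=0$ and $\bar\alpha>0$. Let $E_*=(\pi N/l)^2$ with $N\ge1$ an integer. For every $\lambda>0$, the spectrum of $H$ is almost surely purely absolutely continuous on an interval with right endpoint $E_*$. There are $r_1,r_2,r_3>0$ independent of $\lambda$ such that, for large $\lambda$, the spectrum is almost surely
\begin{itemize}
\item purely absolutely continuous in $(E_*-r_1/\lambda,\,E_*)$,
\item dense pure point in $(E_*-r_3,\,E_*-r_2/\lambda)$.
\end{itemize}
\end{corol}

\begin{proof}
Here $\cJ=\{1,2,3\}$, $B_*=0$ and $c_*=-\lambda\bar\alpha<0$, so the first claim is theorem~\ref{th-dir}. For large $\lambda$ and $0<E_*-E<1/\lambda$ we have $\mathsf E\asymp\lambda$ in the preceding proof. Proposition~\ref{prop-lat} then applies with $k^2=\lambda(E_*-E)$, $\nu\asymp1$ and constants independent of $\lambda$. This gives $r_1$. Near $E_*$ we have $|b_j(E)|\le C/|E-E_*|$, so theorem~\ref{th-red}(b) gives $r_2$ and $r_3$.
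\end{proof}

Theorem~\ref{th-dir} leaves open the case $|\cJ|\ge4$ and the exceptional values of $c_*$. The latter include the equilateral graph with $U_j=0$ and $\bar\alpha=0$. Theorem~\ref{th-high} applies to these graphs as well.

\appendix

\section{Proofs of lemma~\ref{lem-mart} and proposition~\ref{prop-lat}}

\begin{proof}[Proof of lemma~\ref{lem-mart}]
Let $\mathsf V=\sum X_z^2$. In an eigenbasis of $\mathsf M$ one sees that $\tr(\mathsf M^iX\mathsf M^{2j-2-i}X)\le\tr(\mathsf M^{2j-2}X^2)$ for Hermitian $X$ and $0\le i\le2j-2$. So the drift of $\tr\mathsf M^{2j}$ is at most $j(2j-1)\tr(\mathsf M^{2j-2}\mathsf V)$. Moreover $\tr\mathsf V^j\le n(r^2/s_0)^j$. By H\"older's inequality, $(\EE\tr\mathsf M^{2j})^{1/j}$ grows at rate at most $2jn^{1/j}r^2/s_0$. Apply Doob's inequality to the submartingale $\tr\mathsf M^{2j}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-lat}]
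Constants now depend on $d,C_2,b$, and $dp$ is normalized Haar measure. If $k$ is bounded below, we can reduce to $n=0$ by enlarging $C_2$. So we assume that $n=0$ or that $k$ is small. We rescale $p_j=k\tilde p_j$ for $j\le n$. The level surfaces $\{e=E'\}$, $|E'-1|\le2c_0$, then form a compact family of smooth compact analytic surfaces, once we add the limit $k=0$. In that limit the first $n$ terms of $e$ are quadratic.

\emph{The self-consistent equation.} Near $1$ the density of states of $e$ is $k^n$ times a uniformly smooth positive function. Let $|z-1|\le c_0$ and $\Im z\ge0$. Write $\sG(p)=(e(p)-z)^{-1}=\sG^<+\sG^>$, where $\sG^>$ is the part with $|e-1|>2c_0$. Then $|\sG^>|\le C(1+k^{-2}\sum_{j\le n}p_j^2)^{-1}$. Therefore
\[
\int|\sG^>|\le Ck^{\min(n,2)}\log(2/k),\qquad\int\big(|\sG^>|^{4/3}+|\sG^>|^2\big)\le Ck^{\min(n,8/3)} .
\]
So $G(z)=\int\sG\,dp$ satisfies $\nu^2|G'|\le Cu$ and $\nu^2|G|\le Cu\log(2/k)$. The last quantity is small, since $u\le(\nu^2k^{2n})^b\le k^b$ for $n\ge1$. By the contraction principle, $z=1+\nu^2G(z)$ has a solution close to $1$. For this solution, $h_*:=\Im G(z)$ differs from $\Im G(\Re z+i0)$ by $O(uh_*)$, so $h_*\asymp k^n$.

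Put $y=\Im z=\nu^2h_*$, and
\[
h=h_*(e-1),\qquad\tau=\nu^2h_*^2,\qquad m=G(z)/h_* .
\]
Then $h_*\sH=h+\sqrt\tau\,V$, and $g$ has symbol $\sG/h_*$. Also $y\le Cu\le C\tau^b$ and $\tau\le Cu$. The hopping coefficients of $h$ are bounded unless $n=1$, and then they are at most $C/k\le1/\tau$.

Let $w_j=\max(1,(\nu k_j)^{-2})$ and $\|\xi\|^2=\sum\xi_j^2/k_j^2$, where $|\xi_j|\le\pi$. The assumptions give $c\le(\nu k_j)^{-2}\le C/\tau$. Hence $w_j\in[1,\tau^{-2}]$ and $\cD(\xi)\asymp\tau\|\xi\|^2/y^2$.

\emph{An overlap estimate.} The measure $\mathsf P=\nu^2|\sG|^2dp$ has mass one. Both $|\hat K(\xi)|$ and $|\hat F(\xi)|$ are at most $O(\xi)=\nu^2\int|\sG(p)\sG(p+\xi)|\,dp\le1$. We claim that
\begin{equation}\label{overlap}
O(\xi)\le C\min\big(\|\xi\|/y,\ 1/u\big)^{-c}.
\end{equation}
For $1\le\Gamma\le c/u$ let $S=\{|e-\Re z|\le\Gamma y\}$. Then $\mathsf P(S^c)\le C/\Gamma$. By the Cauchy--Schwarz inequality,
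\[
O(\xi)\le2\mathsf P(S^c)^{1/2}+\mathsf P\big(S\cap(S-\xi)\big)^{1/2}.
\]
The set $S\cap(S-\xi)$ is empty unless $\|\xi\|\le C$. On it, the function
\[
\Phi(p)=\frac{e(p+\xi)-e(p)}{\|\xi\|}=\frac4{\|\xi\|}\sum_jk_j^{-2}\sin\frac{\xi_j}2\,\sin\Big(p_j+\frac{\xi_j}2\Big)
\]
is at most $2\Gamma y/\|\xi\|$ in modulus. In the rescaled variables, and with the limits $\xi\to0$ and $k\to0$ added, these functions form a compact family of non-constant analytic functions.

None of them vanishes on an open piece of one of our level surfaces. Suppose that $\Phi=\sum\Phi_j(p_j)$ does, and write $e=\sum\mathsf e_j(p_j)$. Shrinking the piece, we may assume that all $\mathsf e_j'\ne0$ on it. The ratios $\Phi_j'/\mathsf e_j'$ then coincide there. Since $d\ge3$, any two coordinates vary independently on the piece. So the ratios equal one constant $\mu$, and $\mu\ne0$ because $\Phi$ is not constant. For $k=0$ and $n\ge1$ this is impossible, as $\Phi_1$ is affine and $\mathsf e_1$ is quadratic. Otherwise $\Phi$ has mean zero, so $\Phi=\mu(e-2\sum k_j^{-2})$. The level would then be the band centre, which is excluded.

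By compactness, the zeros of $\Phi$ on the level surfaces have uniformly bounded order. By van der Corput's sublevel estimate (see \cite{CCW}), the set $\{|\Phi|\le s\}$ has surface measure at most $Cs^c$ in the rescaled variables. The coarea formula gives $\mathsf P(S\cap(S-\xi))\le C\Gamma(\Gamma y/\|\xi\|)^c$. Taking for $\Gamma$ a small power of $\min(\|\xi\|/y,1/u)$ proves \eqref{overlap}.

Fix $C_3$ such that $O(\xi)\le\kappa/4$ whenever $\|\xi\|\ge C_3y$.

\emph{The bound on $\hat K$.} It remains to consider $\|\xi\|<C_3y$. We have
\[
\hat K(\xi)=\nu^2\int_0^1ds\int\frac{dp}{\big(se(p)+(1-s)e(p+\xi)-z\big)^2}.
\]
Up to a translation in $p$ and a constant $O(\|\xi\|^2)$, the function $se(p)+(1-s)e(p+\xi)$ is of the same form as $e$, with $k_j$ changed by factors $1+O(\xi_j^2)$. The bound on $G'$ therefore gives $|\hat K(\xi)|\le Cu$.

\emph{The bounds on $\hat F$.} Since $|\partial_je|^2\le4e/k_j^2$ and $e|\sG|^2\le C/y^2$,
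\[
\tau\sum_xx_j^2|g(x)|^2=\nu^2\int|\partial_je|^2|\sG|^4\,dp\le\frac C{(k_jy)^2}.
\]
This gives the upper bound in \eqref{C3}. For $\|\xi\|\ge C_3y$ we have $1-\hat F\ge1-\kappa/4\ge(1+\kappa/2)^{-1}$. For smaller $\xi$, choose an integer $N$ with $C_3y\le\|N\xi\|\le2C_3y$. Then $1-\hat F(\xi)\ge N^{-2}(1-\hat F(N\xi))\ge c\|\xi\|^2/y^2$. Thus \eqref{C3} holds with a fixed $C_1$.

\emph{The fourth moment.} Split $g=g^<+g^>$ like $\sG$. By the Hausdorff--Young inequality,
\[
\tau\|g^>\|_4^4\le\nu^2h_*^{-2}\|\sG^>\|_{4/3}^4\le Cu .
\]
Define $O^<$ like $O$, with $\sG^<$ in place of $\sG$. By Plancherel's theorem, $\tau\|g^<\|_4^4\le\tau^{-1}\int(O^<)^2d\xi$. Moreover $\int O^<d\xi=\nu^2\|\sG^<\|_1^2\le C\tau\log^2y$. The set $\|\xi\|\le\sqrt y$ has measure at most $Ck^ny^{d/2}\le C\tau\sqrt y$. Outside it, $O^<\le Cu^{c/2}$ by \eqref{overlap}. Since $\tau\le Cy$ and $u\le C\tau^b$, we obtain $\tau\|g\|_4^4\le\tau^a/2$ for some fixed $a\in(0,1/10]$.

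All assumptions of theorem~\ref{th-crit} hold when $u$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman, S.~Molchanov: \emph{Localization at large disorder and at extreme energies: an elementary derivation.} Commun. Math. Phys. {\bf157} (1993) 245--278.

\bibitem{ASW} M.~Aizenman, R.~Sims, S.~Warzel: \emph{Absolutely continuous spectra of quantum tree graphs with weak disorder.} Commun. Math. Phys. {\bf264} (2006) 371--389.

\bibitem{BDH} A.~Black, R.~Drogin, F.~Hern\'andez: \emph{Self-consistent equations and quantum diffusion for the Anderson model.} Preprint (2025).

\bibitem{BGP} J.~Br\"uning, V.~Geyler, K.~Pankrashkin: \emph{Spectra of self-adjoint extensions and applications to solvable Schr\"odinger operators.} Rev. Math. Phys. {\bf20} (2008) 1--70.

\bibitem{CCW} A.~Carbery, M.~Christ, J.~Wright: \emph{Multidimensional van der Corput and sublevel set estimates.} J. Amer. Math. Soc. {\bf12} (1999) 981--1015.

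\bibitem{DKS} M.~Drabkin, W.~Kirsch, H.~Schulz-Baldes: \emph{Transport in the random Kronig--Penney model.} J. Math. Phys. {\bf53} (2012) 122109.

\bibitem{El} A.~Elgart: \emph{Lifshitz tails and localization in the three-dimensional Anderson model.} Duke Math. J. {\bf146} (2009) 331--360.

\bibitem{ESY} L.~Erd\H os, M.~Salmhofer, H.-T.~Yau: \emph{Quantum diffusion for the Anderson model in the scaling limit.} Ann. Henri Poincar\'e {\bf8} (2007) 621--685.

\bibitem{EHS} P.~Exner, M.~Helm, P.~Stollmann: \emph{Localization on a quantum graph with a random potential on the edges.} Rev. Math. Phys. {\bf19} (2007) 923--939.

\bibitem{JL} V.~Jak\v si\'c, Y.~Last: \emph{Spectral structure of Anderson type Hamiltonians.} Invent. Math. {\bf141} (2000) 561--577.

\bibitem{KP} F.~Klopp, K.~Pankrashkin: \emph{Localization on quantum graphs with random vertex couplings.} J. Stat. Phys. {\bf131} (2008) 651--673; arXiv:0710.3065.

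\bibitem{O} OpenAI: \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three.} Preprint (September 2026), github.com/openai/math.

\bibitem{SW} B.~Simon, T.~Wolff: \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians.} Commun. Pure Appl. Math. {\bf39} (1986) 75--90.

\bibitem{vSW} P.~von Soosten, S.~Warzel: \emph{Random characteristics for Wigner matrices.} Electron. Commun. Probab. {\bf24} (2019), paper no.~75.

\end{thebibliography}
\end{document}
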